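\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}_H}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\ef}{\hfill$\blacksquare$\vskip 3mm}

\begin{document}
\title{Uniqueness in critical spaces for the weak solutions\\
of the viscous primitive equations}
\author{Claude}
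\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the two-dimensional viscous primitive equations with stress-free
boundaries have exactly one weak solution for every $L^2$ datum. In three
dimensions the same is true if the vertically integrated energy of the datum
belongs to the critical Besov space $B^{-1}_{\infty,2}$. This covers all data in
$L^4$ and all data in $H^{1/2}$, whatever their size.
\end{abstract}

\section{Introduction}

The subject of this paper is the system of viscous primitive equations in the
layer $\Omega=\T^2\times(0,1)$, $\T=\R/\Z$:
\begin{equation}\label{PE}
\left\{
\begin{array}{l}
\p_tv+v\cdot\na_Hv+w\p_zv-\Delta v+\alpha v^\perp+\na_Hp=0,\\
\p_zp=0,\qquad \dv v+\p_zw=0,\\
(\p_zv,w)|_{z=0,1}=0,\qquad v|_{t=0}=v_0.
\end{array}
\right.
\end{equation}
The unknowns are the horizontal velocity $v(t,x,z)\in\R^2$, the vertical velocity
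$w$ and the pressure $p$. The constant $\alpha\in\R$ is the Coriolis parameter,
and the index $H$ refers to $x=(x_1,x_2)\in\T^2$. We write $u=(v,w)$ and
$\overline f=\int_0^1f\,dz$. The constraints in \eqref{PE} amount to
\[
w=-\int_0^z\dv v\,dz',\qquad
v(t)\in\cH:=\{v\in L^2(\Omega;\R^2):\ \dv\overline v=0\}.
\]
The solutions which do not depend on $x_2$ are those of the two-dimensional
primitive equations.

Lions, Temam and Wang \cite{LTW1,LTW2} constructed global weak solutions for
$L^2$ data. Strong solutions with $H^1$ data were obtained locally in time in
\cite{GMR} and globally by Cao and Titi \cite{CT}, see also \cite{Kob,KZ}. The
uniqueness of the weak solutions has remained open, even in two dimensions; we
refer to the survey \cite{LT2}. For various boundary conditions, it is known if
$\p_zv_0\in L^2$ \cite{BGMR,Med,Ju1}, if $v_0$ is continuous \cite{KPRZ}, and for
small $L^\infty$ perturbations of data with one vertical derivative \cite{LT1}.
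Giga et al.\ \cite{GG1} solved the system in $L^\infty_xL^1_z$ when the rough part
of the datum is small. Other sufficient conditions are given in \cite{Ju2,BI}. As
far as we know, uniqueness has not been proved for general bounded data.

Our notion of solution is the usual one, except that no energy inequality is
required.

\begin{Definition}\label{def:weak}
A weak solution of \eqref{PE} with datum $v_0\in\cH$ is a function
$v\in C_w([0,\infty);\cH)\cap L^2_{loc}([0,\infty);H^1)$ such that
\[
\int_\Omega v(t)\cdot\varphi(t)-\int_\Omega v_0\cdot\varphi(0)
=\int_0^t\!\!\int_\Omega\Big(v\cdot\p_t\varphi-\na v:\na\varphi
-(u\cdot\na v+\alpha v^\perp)\cdot\varphi\Big)
\]
for all $t\ge0$ and all $\varphi$ smooth up to the boundary with
$\dv\overline\varphi=0$.
\end{Definition}

To find the right spaces, let us forget the boundary and the rotation. The
equations are then invariant under $v\mapsto\mu v(\mu^2t,\mu x,\mu z)$, and the
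{\it column energy}
\[
E(t,x):=\int|v(t,x,z)|^2dz
\]
is changed into $\mu E(\mu^2t,\mu x)$. Thus $B^{-1}_{\infty,r}(\T^2)$ and
$L^2(\T^2)$ are critical spaces for $E_0:=E|_{t=0}$. For two-dimensional flows the
energy space itself is critical.

However, scaling is not the only issue. The equation for the difference $\phi$ of
two solutions contains the term $\delta w\,\p_zv$, where $\delta w$ is as singular
as $\na_H\phi$. In the energy estimate this term has the same order as the
viscosity, and its coefficient is large. It can be absorbed directly only if $v$
is small in $L^\infty$, up to a more regular function.

A similar situation was met by Chen, Miao and Zhang \cite{CMZ} for the
compressible Navier-Stokes equations, where a large critical density multiplies
the second order terms. They gave each frequency a weight which measures how much
the diffusion has acted on it before time $T$. In the weighted norm a large
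critical function becomes small as $T\to0$. We use this idea for the column
energy. The smallness of $E_0$ in the weighted norm allows us to bound $E$, for
{\it every} weak solution, by a decreasing envelope $\la(t)$ of critical size. The
envelope then serves as a time weight in the functional
\[
\|\phi\|_{L^2}^2+2\int_{\T^2}(E+66\la)\,\max_z|\Phi|^2\,dx,\qquad
\Phi=\int_0^z(\phi-\overline\phi)\,dz' .
\]
Two further observations make this functional work. First, the vertical
transport, which is supercritical, disappears from the equations of $E$ and of
$\max_z|\Phi|$. Second, the dissipation in the equation of $E$ produces exactly
the quantity needed to absorb $\delta w\,\p_zv$.

We can now state the results.

\begin{Theorem}\label{thm:2D}
Let $v_0\in\cH$ be independent of $x_2$. Then \eqref{PE} has exactly one weak
solution which is independent of $x_2$.
\end{Theorem}

\begin{Theorem}\label{thm:3D}
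Let $v_0\in\cH$ and $E_0=\overline{|v_0|^2}$. The system \eqref{PE} has exactly
one weak solution in each of the following cases.

(a) {\bf Large critical data:} $E_0\in B^{-1}_{\infty,2}(\T^2)$.

(b) {\bf Endpoint:} $v_0\in H^\sigma(\Omega)$ for some $\sigma\in(0,1]$, and
\[
\limsup_{k\to\infty}2^{-k}\|\Delta_kE_0\|_{L^\infty}<\delta_\sigma,
\]
where $\delta_\sigma>0$ depends only on $\sigma$ and $\alpha$.
\end{Theorem}

\begin{Remark}
Since $L^2(\T^2)\subset B^{-1}_{\infty,2}$, case (a) contains $L^4_xL^2_z$. Hence
it contains $L^q(\Omega)$ for $4\le q\le\infty$, and $H^{1/2}(\Omega)$. Case (b)
allows small point singularities like $|(x,z)-(x_0,z_0)|^{-1}$. We also prove that
all weak solutions satisfy the energy equality (Proposition \ref{prop:reg}), and
that the solutions above depend continuously on the datum in $L^2$ (Corollary
\ref{cor:cont}).
\end{Remark}

\begin{Remark}
General $L^2$ data in three dimensions are supercritical and are not covered.
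Theorem \ref{thm:3D} needs no vertical regularity, but it needs horizontal
integrability, so it does not contain the result of \cite{Ju1}. We do not treat
no-slip boundaries or the coupling with a temperature.
\end{Remark}

The paper is arranged in the following way. Section 2 contains the notation and
the basic properties of weak solutions. The weighted spaces are defined in Section
3. Sections 4 and 5 give the estimates of the column energy and of the difference
of two solutions. The envelope is constructed in Section 6, and the theorems are
proved in Section 7.

\section{The functional spaces and the weak solutions}

Let $(\Delta_k)_{k\ge-1}$ be the inhomogeneous Littlewood-Paley blocks on $\T^2$,
and set
\[
\|g\|_{B^{-1}_{\infty,r}}=\big\|2^{-k}\|\Delta_kg\|_{L^\infty}\big\|_{\ell^r}.
\]
For $k\ge-1$ and $0<t\le1$ we have (see \cite[Chapter 2]{BCD})
\begin{equation}\label{LP}
\|\Delta_kg\|_{L^\infty}\le C2^k\|\Delta_kg\|_{L^2},\qquad
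\|e^{t\Delta_H}\Delta_kg\|_{L^\infty}\le Ce^{-c4^kt}\|\Delta_kg\|_{L^\infty}.
\end{equation}
We denote by $\|\cdot\|$ the norm of $L^2(\Omega)$ or $L^2(\T^2)$, and we put
$|f|_z=(\overline{|f|^2})^{1/2}$, a function of $x$. Up to the end of Section 5,
the constants depend at most on $\alpha$. We shall often use
\begin{equation}\label{vert}
\sup_z|f|^2\le|f|_z^2+2|f|_z|\p_zf|_z,\qquad \sup_z|w|\le\sqrt2\,|\na_Hv|_z,
\end{equation}
and Ladyzhenskaya's inequality
\begin{equation}\label{Lad}
\|g\|_{L^4(\T^2)}^2\le C\|g\|\,\|g\|_{H^1(\T^2)}.
\end{equation}
The latter applies to $g=|f|_z$, because $|\na_Hg|\le|\na_Hf|_z$.

Weak solutions exist for all $v_0\in\cH$ by Galerkin's method \cite{LTW1,LTW2}.
If $v_0$ is independent of $x_2$, so are the Fourier-Galerkin approximations and
their limit. We also need the strong solutions of Cao and Titi.

\begin{Theorem}[\cite{CT}; see \cite{LT1,GG2} for this setting and the smoothness]
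\label{thm:CT}
For $v_0\in\cH\cap H^1$, the system \eqref{PE} has a solution
$v\in C([0,\infty);H^1)\cap L^2_{loc}([0,\infty);H^2)$, which is $C^\infty$ on
$(0,\infty)\times\overline\Omega$.
\end{Theorem}

To a weak solution we associate
\[
E=|v|_z^2,\qquad D=|\na v|_z^2,\qquad \cR=\overline{v\otimes v},\qquad
m=\int_\Omega v .
\]
Let $\mathbb Q$ be the projector on gradients in $\T^2$. Split an arbitrary test
function as $(\varphi-\mathbb Q\overline\varphi)+\mathbb Q\overline\varphi$. We
find that the first equation of \eqref{PE} holds against all test functions which
are smooth up to the boundary, with
\begin{equation}\label{press}
\na_Hp=-\mathbb Q(\dv\cR+\alpha\overline v^\perp)
=\na_H\pi-\alpha(\overline v-m)^\perp,\qquad
-\Delta_H\pi=\p_i\p_j\cR_{ij},\quad\int_{\T^2}\pi=0 .
\end{equation}
We have $|\dv\cR|\le C\sqrt{ED}$, and $\sqrt E\in L^4((0,T)\times\T^2)$ by
\eqref{Lad}. Therefore $\na_Hp\in L^{4/3}((0,T)\times\T^2)$.

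The next lemma uses renormalization for parabolic equations with an $L^2$ drift,
as in Le Bris and Lions \cite{LL}. It applies here because the pressure is
two-dimensional.

\begin{Lemma}\label{lem:ren}
Let $u=(v,w)$ come from a weak solution. Assume that
$f\in C_w([0,T];\cH)\cap L^2(0,T;H^1)$ satisfies
\[
\p_tf-\Delta f+u\cdot\na f+\na_Hq=g
\]
against all test functions smooth up to the boundary. Assume that $q=q(t,x)$,
$\na_Hq\in L^{4/3}$, and that $g$ and $|g||f|$ are integrable. Then for all
$t\le T$,
\[
\|f(t)\|^2+2\int_0^t\|\na f\|^2=\|f(0)\|^2+2\int_0^t\!\!\int_\Omega g\cdot f.
\]
\end{Lemma}

\pf Since $u\in L^2((0,T)\times\Omega)$, the function $h=g-u\cdot\na f-\na_Hq$ is
integrable. Let
\[
\beta(\xi)=R^2\big((1+|\xi|^2/R^2)^{1/2}-1\big),\qquad\mbox{so that}\quad
|\beta'(\xi)|\le\min(|\xi|,R),\quad 0\le\beta''\le{\rm Id}.
\]
Extend $f$ and $h$ evenly in $z$, mollify $\p_tf-\Delta f=h$ in space, and multiply
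by $\beta'$ of the mollified function. As $\beta'$ and $\beta''$ are bounded, we
can remove the mollification and get
\[
\int_\Omega\beta(f(t))-\int_\Omega\beta(f(0))
+\int_0^t\!\!\int_\Omega\beta''(f)(\na f,\na f)
=\int_0^t\!\!\int_\Omega h\cdot\beta'(f).
\]
The drift gives $\int_\Omega u\cdot\na\beta(f)=0$, since $\beta(f)\in H^1$ and $u$
is divergence free and tangent to the boundary. By \eqref{Lad},
$|f|_z\in L^4((0,T)\times\T^2)$, so $|\na_Hq||f|$ is integrable. We let
$R\to\infty$ by dominated convergence. The pressure term tends to
$-\int_0^t\int_{\T^2}\na_Hq\cdot\overline f=0$. \ef

\begin{Proposition}\label{prop:reg}
Every weak solution belongs to $C([0,\infty);L^2)$, is smooth for $t>0$, and
satisfies
\begin{equation}\label{energy}
\|v(t)\|^2+2\int_0^t\|\na v\|^2=\|v_0\|^2 .
\end{equation}
Two weak solutions which coincide at some time $T>0$ coincide afterwards.
\end{Proposition}

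\pf Lemma \ref{lem:ren} with $f=v$ gives \eqref{energy}, and hence the strong
continuity. The rest is the usual weak-strong argument, see \cite{LT1}. Take $t_0$
with $v(t_0)\in H^1$, and let $v^s$ be the solution of Theorem \ref{thm:CT}
starting from $v(t_0)$. Then $f=v-v^s$ solves the equation of Lemma \ref{lem:ren}
with
\[
g=-\alpha f^\perp-f\cdot\na_Hv^s-(w-w^s)\p_zv^s .
\]
By \eqref{vert} and \eqref{Lad},
\begin{align*}
\int_\Omega|g||f|&\le|\alpha|\|f\|^2
+C\int_{\T^2}(|f|_z+|\na f|_z)\,|f|_z\,|\na v^s|_z\\
&\le\|\na f\|^2+C\big(1+\|v^s\|_{H^1}^2\|v^s\|_{H^2}^2\big)\|f\|^2 .
\end{align*}
Gronwall's lemma gives $v=v^s$ for $t\ge t_0$. Almost every $t_0$ is admissible,
so $v$ is smooth for $t>0$. Then every $t_0>0$ is admissible, which proves the last
statement. \ef

\section{Estimates of the heat flow in the weighted Besov spaces}

For $0<T\le1$ and $k\ge-1$ we set
\[
\om_k(T)=\big(1-e^{-4^kT}\big)^{1/4}\sim\min(1,2^k\sqrt T)^{1/2}.
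\]
The weights of \cite{CMZ} are built from $(1-e^{-c4^kT})^{1/2}$ by a summation in
$k$, which makes them vary slowly. For our purpose a square root has the same
effect.

\begin{Definition}
For $r\in\{2,\infty\}$, let
$\|g\|_{B^{-1}_{\infty,r}(\om)}
=\big\|\om_k(T)2^{-k}\|\Delta_kg\|_{L^\infty}\big\|_{\ell^r}$.
\end{Definition}

\begin{Remark}
We have $\om_k\le1$, and $\om_k(T)\to0$ as $T\to0$ for each $k$. Hence
\begin{equation}\label{small}
\begin{split}
&\lim_{T\to0}\|g\|_{B^{-1}_{\infty,2}(\om)}=0\qquad\mbox{if }g\in B^{-1}_{\infty,2},\\
&\lim_{T\to0}\|g\|_{B^{-1}_{\infty,\infty}(\om)}
\le\limsup_{k\to\infty}2^{-k}\|\Delta_kg\|_{L^\infty}.
\end{split}
\end{equation}
\end{Remark}

\begin{Proposition}\label{prop:heat}
There is a constant $C_1$ such that for $0<T\le1$,
\[
\|e^{t\Delta_H}g\|_{L^2(0,T;L^\infty)}\le C_1\|g\|_{B^{-1}_{\infty,2}(\om)},\qquad
\sup_{0<t\le T}\sqrt t\,\|e^{t\Delta_H}g\|_{L^\infty}
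\le C_1\|g\|_{B^{-1}_{\infty,\infty}(\om)}.
\]
\end{Proposition}

\pf Let $h(s)=\min(s,1/s)^{1/2}$, so that $se^{-cs^2}\le C\min(1,s)^{1/2}h(s)$.
Taking $s=2^k\sqrt t$ and using \eqref{LP}, we obtain for $t\le T$
\[
\sqrt t\,\|e^{t\Delta_H}g\|_{L^\infty}
\le C\sum_kh(2^k\sqrt t)\,\om_k(T)2^{-k}\|\Delta_kg\|_{L^\infty}.
\]
The second inequality follows from $\sum_kh(2^k\sqrt t)\le C$. For the first one,
we also use the Cauchy-Schwarz inequality in $k$ and
$\int_0^\infty h(2^k\sqrt t)\,dt/t\le C$. \ef

\section{Estimates of the column energy}

Let $v$ be a weak solution. For $t>0$ we multiply \eqref{PE} by $2v$ and integrate
in $z$. The vertical flux vanishes at $z=0,1$, so \eqref{press} leads to
\begin{equation}\label{Eeq}
\p_tE-\Delta_HE+2D+\dv J=-2\alpha\,\overline v\cdot m^\perp,\qquad
J=\overline{|v|^2v}+2\pi\overline v .
\end{equation}
We now compare $E$ with the heat flow of its initial value. The backward heat
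kernel is used as in \cite{CKN}, and the supremum over its centers as in the local
energy estimates of \cite{LR}.

\begin{Proposition}\label{prop:E}
There exists $\ep_0\in(0,1)$ with the following property. Let $v$ be a weak
solution, $0\le s<t_*$, and
$\Lambda=\|e^{(t_*-s)\Delta_H}E(s)\|_{L^\infty}$. If
$(t_*-s)(1+\Lambda^2)\le\ep_0$, then
\[
\|E(t_*)\|_{L^\infty}\le2\Lambda .
\]
\end{Proposition}

\pf We may assume that $s=0$ and, by \eqref{energy}, that $\Lambda>0$. By
Proposition \ref{prop:reg}, the function
\[
F(t)=\|e^{(t_*-t)\Delta_H}E(t)\|_{L^\infty}
\]
is continuous on $[0,t_*]$. We regard all functions as periodic in $x\in\R^2$. Fix
$x_0\in\R^2$ and put, for $0<t<t_*$,
\[
r=\sqrt{t_*-t}\le1,\qquad\rho=|x-x_0|/r,\qquad
\Gamma=c_*r^{-2}e^{-\rho^2/4},
\]
where $c_*$ is such that $\int\Gamma=1$. In this proof, integrals without a domain
are over $\R^2$. The integral of $E(t)$ over any disc of radius $r$ is at most
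$Cr^2F(t)$. Covering the plane by such discs, we get
\begin{equation}\label{cover}
\int(1+\rho)^{-3}E\le Cr^2F .
\end{equation}
Since $|m|^2\le\int_{\T^2}E\le F$ and $\int\Gamma|\overline v|\le F^{1/2}$,
equation \eqref{Eeq} gives
\begin{equation}\label{GE}
\frac d{dt}\int\Gamma E+2\int\Gamma D\le\int\na_H\Gamma\cdot J+CF .
\end{equation}

\noindent{\bf Step 1.} The flux. We claim that
\begin{equation}\label{flux}
\Big|\int\na_H\Gamma\cdot J\Big|\le Cr^{-1}\big(W+F^{3/2}\big),\qquad
W:=\int\Gamma e^{2\rho}\,\overline{|v|^3}.
\end{equation}
For the first part of $J$, this follows from $|\na_H\Gamma|=\rho\Gamma/(2r)$.

To treat the pressure, let $B_k$ be the disc of center $y_k=x_0+rk$, $k\in\Z^2$,
and radius $r$. Take a smooth partition of unity $(\chi_k)$ with
${\rm supp}\,\chi_k\subset B_k$ and $|\na_H\chi_k|\le C/r$. Then
\[
\int\pi\,\overline v\cdot\na_H\Gamma=\sum_k\int\pi g_k,\qquad
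g_k=\overline v\cdot\na_H(\chi_k\Gamma).
\]
We have $\int g_k=0$, and $|g_k|\le Cr^{-1}\gamma_k\sqrt E\,1_{B_k}$ with
$\gamma_k=(1+|k|)\sup_{B_k}\Gamma$. These numbers satisfy
\begin{equation}\label{gamma}
\sum_kr^2\gamma_k\le C,\qquad\gamma_k\le C\,\Gamma e^{2\rho}\quad\mbox{on }2B_k .
\end{equation}
Let $\psi_k$ be the Newtonian potential with $\Delta_H\psi_k=g_k$. As $g_k$ has
mean zero, $\na_H^j\psi_k=O(|x|^{-1-j})$ at infinity, and
\[
|\na_H^2\psi_k|\le Cr\|g_k\|_{L^1}|x-y_k|^{-3}\qquad\mbox{outside }2B_k .
\]
At a fixed time $t>0$ the functions $\pi$ and $\cR$ are bounded. We can therefore
integrate by parts in \eqref{press}, and find
$\int\pi g_k=-\int\cR:\na_H^2\psi_k$. Recall that $|\cR|\le E$. On $2B_k$ we use
the Calder\'on-Zygmund inequality in $L^3$. Outside $2B_k$ we use \eqref{cover}
with center $y_k$. This gives
\[
\Big|\int\pi g_k\Big|\le C\|E\|_{L^{3/2}(2B_k)}\|g_k\|_{L^3}+CF\|g_k\|_{L^1}
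\le Cr^{-1}\gamma_k\Big(\int_{2B_k}E^{3/2}+r^2F^{3/2}\Big).
\]
Since $E^{3/2}\le\overline{|v|^3}$, summation in $k$ and \eqref{gamma} prove
\eqref{flux}.

\vskip2mm
\noindent{\bf Step 2.} The cubic term. By H\"older's inequality, the embedding
$H^1\subset L^6$ on $\R^2\times(0,1)$ and \eqref{cover},
\[
W\le\|\Gamma^{1/2}v\|_{L^6}^{3/2}\Big(\int\Gamma^{1/3}e^{8\rho/3}E\Big)^{3/4}
\le C\Big(\int\Gamma D+r^{-2}F\Big)^{3/4}\,rF^{3/4}.
\]
Hence \eqref{flux} and Young's inequality yield
\[
\Big|\int\na_H\Gamma\cdot J\Big|\le\int\Gamma D+CF^3+Cr^{-3/2}F^{3/2}.
\]

\noindent{\bf Step 3.} Conclusion. We insert this in \eqref{GE}, integrate in time
and take the supremum over $x_0$:
\[
F(t)\le\Lambda+C\int_0^t\big(F^3+(t_*-\tau)^{-3/4}F^{3/2}+F\big)\,d\tau .
\]
If $F\le2\Lambda$ on $[0,t]$, the right hand side is at most
\[
\Lambda\Big(1+C\big(t_*\Lambda^2+(t_*\Lambda^2)^{1/4}+t_*\big)\Big)\le\frac32\Lambda,
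\]
provided $\ep_0$ is small. By continuity, $F\le2\Lambda$ on $[0,t_*]$. \ef

\section{Estimates of the difference of two solutions}

Let $v_1,v_2$ be two weak solutions. In this section $E,D,J$ denote the sums
$E_1+E_2$, $D_1+D_2$, $J_1+J_2$ of the quantities attached to them. We assume that
\begin{equation}\label{env}
E(t,x)\le\la(t)\ \mbox{ on }(0,T],\qquad
\la\ge1\mbox{ is nonincreasing and locally Lipschitz}.
\end{equation}
Let $I[f]=\int_0^z(f-\overline f)\,dz'$; this is the vertical primitive of the
baroclinic mode of \cite{CT}. We define
\[
\phi=v_1-v_2,\qquad\Phi=I[\phi],\qquad M=\max_{0\le z\le1}|\Phi|,\qquad
a=|\na\phi|_z,\qquad b=|\phi|_z .
\]
Then
\begin{equation}\label{Phi}
\Phi|_{z=0,1}=0,\qquad\phi=\overline\phi+\p_z\Phi,\qquad
\delta w:=w_1-w_2=-\dv\Phi .
\end{equation}

\begin{Lemma}\label{lem:phi}
For $0<t\le T$,
\begin{equation}\label{phiest}
\frac d{dt}\|\phi\|^2+\|\na\phi\|^2\le2\int_{\T^2}DM^2+2\la\|\phi\|^2 .
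\end{equation}
\end{Lemma}

\pf The energy estimate for the difference reads
\[
\frac12\frac d{dt}\|\phi\|^2+\|\na\phi\|^2
=-\int_\Omega(\phi\cdot\na_Hv_2+\delta w\,\p_zv_2)\cdot\phi .
\]
We insert \eqref{Phi} and move the derivatives off $\Phi$. The two terms containing
$\p_i\p_zv_2$ cancel, as they do for a Jacobian. Using also
$\dv\overline\phi=0$, we find that the right hand side equals
\[
\sum_{i=1}^2\int_\Omega\Phi^i\big(\p_iv_2\cdot\p_z\phi-\p_zv_2\cdot\p_i\phi\big)
+\int_\Omega(\overline\phi\cdot\na_H\phi)\cdot v_2 .
\]
This is at most
\[
\int_{\T^2}\big(M\sqrt D+\sqrt\la\,b\big)a
\le\frac12\|\na\phi\|^2+\int_{\T^2}DM^2+\la\|\phi\|^2,
\]
which proves the lemma. \ef

We apply $I$ to \eqref{PE}, writing $u\cdot\na v=\dv(v\otimes v)+\p_z(wv)$. The
pressure is eliminated. The boundary conditions give $I[\p_z(wv)]=wv$ and
$I[\p_z^2v]=\p_z^2I[v]$. Consequently
\begin{equation}\label{Phieq}
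\p_t\Phi-\Delta\Phi+\alpha\Phi^\perp
=-(w_1v_1-w_2v_2)-I\big[\dv(v_1\otimes v_1-v_2\otimes v_2)\big].
\end{equation}

\begin{Lemma}\label{lem:M}
The function $M$ is locally Lipschitz on $(0,T]\times\T^2$. For almost every $t$
we have, in the sense of distributions on $\T^2$,
\begin{equation}\label{Meq}
\p_tM^2-\Delta_HM^2+|\na_HM|^2\le G:=
CM\big(\sqrt D\,b+\sqrt\la\,a\big)+C\big(\la+\sqrt{\la D}\big)M^2 .
\end{equation}
\end{Lemma}

\pf By \eqref{Phi},
\[
w_1v_1-w_2v_2=w_1\p_z\Phi+w_1\overline\phi-v_2\dv\Phi .
\]
So \eqref{Phieq} can be written as
\[
\p_t\Phi-\Delta\Phi+w_1\p_z\Phi+\alpha\Phi^\perp=v_2\dv\Phi+S,\qquad
S=-w_1\overline\phi-I\big[\dv(v_1\otimes\phi+\phi\otimes v_2)\big].
\]
From \eqref{vert} and the Cauchy-Schwarz inequality in $z$,
\[
\sup_z|S|\le C\big(\sqrt D\,b+\sqrt\la\,a\big),\qquad
\sup_z|v_2|^2\le\la+2\sqrt{\la D}.
\]
We multiply the equation by $2\Phi$ and use
$2|\Phi||v_2||\dv\Phi|\le|\na_H\Phi|^2+2|v_2|^2|\Phi|^2$. It follows that
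\begin{equation}\label{Phisq}
(\p_t-\Delta_H-\p_z^2+w_1\p_z)|\Phi|^2+|\na_H\Phi|^2\le G .
\end{equation}

Since $\Phi$ is smooth for $t>0$, the function $M$ is locally Lipschitz and
$M^2(t,\cdot)$ is semiconvex. By Alexandrov's theorem \cite[Chapter 6]{EG},
$M^2(t,\cdot)$ has a second order expansion almost everywhere. Its distributional
Laplacian is a measure with nonnegative singular part, whose absolutely continuous
part is the pointwise Laplacian. It is thus enough to check \eqref{Meq} at the
points $(t,x)$ where $M$ is differentiable and this expansion exists.

If $M(t,x)=0$, then $\p_tM^2=0$, $\na_HM=0$ and $\Delta_HM^2\ge0$, so \eqref{Meq}
holds. Otherwise the maximum is attained at some $z_*\in(0,1)$, where
$\p_z|\Phi|^2=0$ and $\p_z^2|\Phi|^2\le0$. Moreover, $M^2-|\Phi(\cdot,\cdot,z_*)|^2$
has a minimum at $(t,x)$. Therefore
\[
\p_tM^2=\p_t|\Phi|^2,\qquad|\na_HM|\le|\na_H\Phi|,\qquad
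\Delta_HM^2\ge\Delta_H|\Phi|^2,
\]
with the right hand sides taken at $(t,x,z_*)$. Now \eqref{Meq} follows from
\eqref{Phisq}. \ef

The main estimate controls the term $\int DM^2$ in \eqref{phiest}.

\begin{Proposition}\label{prop:Y}
Let $Y(t)=\int_{\T^2}(E+66\la)M^2$. There is a constant $C_0\ge1$ such that, almost
everywhere on $(0,T)$,
\begin{equation}\label{Yest}
Y'+\int_{\T^2}DM^2\le\frac{\la'}{2\la}Y+\frac12\|\na\phi\|^2
+C_0\la^2\big(\|\phi\|^2+Y\big).
\end{equation}
In particular, $H=\|\phi\|^2+2Y$ satisfies
\begin{equation}\label{Hest}
H'\le4C_0\la^2H .
\end{equation}
\end{Proposition}

\pf All the integrals below are over $\T^2$. Note that
\begin{equation}\label{Yeq}
66\la\|M\|^2\le Y\le67\la\|M\|^2 .
\end{equation}
We test \eqref{Meq} with $E+66\la$. We test \eqref{Eeq}, summed over the two
solutions, with $M^2$; its right hand side is bounded by $C\la$. Adding the two
relations, we get
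\[
Y'+2\int DM^2+66\la\|\na_HM\|^2\le66\la'\|M\|^2+C\la\|M\|^2+K_1+K_2+K_3,
\]
where
\[
K_1=-2\int\na_HE\cdot\na_HM^2,\qquad K_2=67\la\int G,\qquad
K_3=\int J\cdot\na_HM^2 .
\]
Since $|\na_HE|\le2\sqrt{\la D}$,
\[
K_1\le8\int\sqrt{\la D}\,M|\na_HM|\le\frac14\int DM^2+64\la\|\na_HM\|^2 .
\]
By Young's inequality and $\la\ge1$,
\begin{align*}
K_2&\le C\int\Big(\la\sqrt D\,Mb+\la^{3/2}Ma+\la^2M^2+\la^{3/2}\sqrt D\,M^2\Big)\\
&\le\frac14\int DM^2+\frac12\|\na\phi\|^2+C\la^2\|\phi\|^2+C\la^3\|M\|^2 .
\end{align*}
For $K_3$, we deduce from \eqref{vert} and \eqref{press} that
\[
|J|^2\le C\la^2\big(\la+\sqrt{\la D}\big)+C\la(\pi_1^2+\pi_2^2),\qquad
\|\pi_i\|_{L^4}\le C\|E\|_{L^4}\le C\la .
\]
Hence, with the help of \eqref{Lad},
\begin{align*}
K_3&\le\la\|\na_HM\|^2+\la^{-1}\int|J|^2M^2\\
&\le\la\|\na_HM\|^2+C\int\big(\la^2+\la^{3/2}\sqrt D\big)M^2+C\la^2\|M\|_{L^4}^2\\
&\le2\la\|\na_HM\|^2+\frac14\int DM^2+C\la^3\|M\|^2 .
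\end{align*}
The terms containing $\na_HM$ are absorbed by the left hand side. By \eqref{Yeq}
and $\la'\le0$, we have $\la^3\|M\|^2\le\la^2Y$ and
$66\la'\|M\|^2\le\la'Y/(2\la)$. This proves \eqref{Yest}. Adding twice \eqref{Yest}
to \eqref{phiest} gives \eqref{Hest}. \ef

The weight $\la$ may be unbounded near $t=0$, so it is not obvious that $Y$
vanishes there. We shall start from the following rough bound.

\begin{Lemma}\label{lem:rough}
If $v_1$ and $v_2$ have the same datum $v_0$, then
\begin{equation}\label{rough}
\frac{Y(t)}{\sqrt{\la(t)}}\le C\|v_0\|\Big(\la(t)\int_0^t\la\Big)^{1/2}\|\phi(t)\| .
\end{equation}
\end{Lemma}

\pf By \eqref{vert}, the $L^2_z$ norm of the right hand side of \eqref{Phieq} is at
most $C\sqrt{\la D}$. The function $\Phi$ vanishes on the boundary, and it tends to
$0$ in $L^2$ as $t\to0$. So the energy estimate and \eqref{energy} give
\[
\|\Phi(t)\|\le C\int_0^t\sqrt\la\,\|\sqrt D\|\le C\|v_0\|\Big(\int_0^t\la\Big)^{1/2}.
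\]
It remains to use \eqref{Yeq} and
$\|M\|^2\le2\|\Phi\|\|\p_z\Phi\|\le2\|\Phi\|\|\phi\|$. \ef

\section{The construction of the envelope}

In this section $v$ is a single weak solution and $E$ is its column energy.

\begin{Proposition}\label{prop:env}
(a) Assume that $E_0\in B^{-1}_{\infty,2}$, or that $v$ is independent of $x_2$.
Then $E\in L^2(0,T;L^\infty)$ for some $T>0$.

(b) Assume that $E\in L^2(0,T;L^\infty)$. Then, after reducing $T$, there is a
nonincreasing, locally Lipschitz function $\la\in L^2(0,T)$ with $E\le\la$ on
$(0,T]$.

(c) Assume that $\limsup_{k\to\infty}2^{-k}\|\Delta_kE_0\|_{L^\infty}<\delta$ and
$2C_1^2\delta^2\le\ep_0$. Then $E\le2C_1\delta\,t^{-1/2}$ for small $t>0$.
\end{Proposition}

\pf Set $\ell(t)=\|E(t)\|_{L^\infty}$ and
$\Lambda(t)=\|e^{t\Delta_H}E_0\|_{L^\infty}$. The function $\Lambda$ is
nonincreasing.

(a) Let $E_0\in B^{-1}_{\infty,2}$. By \eqref{small} we can choose $T$ such that
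\[
T+C_1^2\|E_0\|_{B^{-1}_{\infty,2}(\om)}^2\le\ep_0 .
\]
For $t\le T$, Proposition \ref{prop:heat} gives
$t(1+\Lambda(t)^2)\le T+\int_0^T\Lambda^2\le\ep_0$. Proposition \ref{prop:E} then
shows that $\ell\le2\Lambda\in L^2(0,T)$.

If $v$ is independent of $x_2$, then
\[
\ell\le\int_\T(E+|\p_1E|)\,dx_1\le\|v\|^2+2\|v\|\|\na v\|,
\]
and this belongs to $L^2(0,T)$ by \eqref{energy}.

(b) Reduce $T$ so that $T+\int_0^T\ell^2\le\ep_0$. Given $t\le T$, choose
$s\in(0,t)$ with $\ell(s)\le t^{-1}\int_0^t\ell$. Then
\[
(t-s)(1+\ell(s)^2)\le t+\int_0^t\ell^2\le\ep_0 .
\]
By Proposition \ref{prop:E},
\[
\ell(t)\le2\ell(s)\le\la(t):=\frac2t\int_0^t\ell^*,
\]
where $\ell^*$ is the decreasing rearrangement of $\ell$ on $(0,T)$. The function
$\la$ is nonincreasing and locally Lipschitz. It is in $L^2(0,T)$ by Hardy's
inequality.

(c) By \eqref{small}, there is $T\le\ep_0/2$ with
$\|E_0\|_{B^{-1}_{\infty,\infty}(\om)}\le\delta$. Proposition \ref{prop:heat} gives
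$\sqrt t\,\Lambda(t)\le C_1\delta$ on $(0,T]$, and we conclude by Proposition
\ref{prop:E}. \ef

\section{The proof of uniqueness}

The existence of a weak solution was recalled in Section 2. By Proposition
\ref{prop:reg}, it suffices to show that two solutions $v_1,v_2$ with the same
datum coincide for a short time. We use the notation of Section 5 and put
\[
g=\frac12\|\na\phi\|^2+C_0\la^2\|\phi\|^2 .
\]
From now on $C$ may depend on the two solutions.

In view of Proposition \ref{prop:env}(a), Theorem \ref{thm:2D} and Theorem
\ref{thm:3D}(a) are consequences of the following criterion.

\begin{Proposition}\label{prop:crit}
Two weak solutions with the same datum which belong to $L^4(0,T;L^\infty_xL^2_z)$
for some $T>0$ are equal.
\end{Proposition}

\pf We add the two envelopes of Proposition \ref{prop:env}(b) and the constant $1$.
This gives a function $\la\in L^2(0,T)$ satisfying \eqref{env}, and then
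$g\in L^1(0,T)$. Since $\la$ is nonincreasing,
$\la(t)\int_0^t\la\le\int_0^t\la^2$. Hence \eqref{rough} shows that
$Y(s)/\sqrt{\la(s)}\to0$ as $s\to0$. By \eqref{Yest},
\[
\Big(\frac Y{\sqrt\la}\Big)'\le C_0\la^2\frac Y{\sqrt\la}+\frac g{\sqrt\la}.
\]
We apply Gronwall's lemma on $[s,t]$, use that $\la^{-1/2}$ is nondecreasing, and
let $s\to0$. We obtain
\[
Y(t)\le\exp\big(C_0\|\la\|_{L^2(0,T)}^2\big)\int_0^tg .
\]
Thus $Y(t)\to0$ as $t\to0$. Also $\|\phi(t)\|\to0$ by Proposition \ref{prop:reg},
so $H(t)\to0$. Since $\la^2$ is integrable, \eqref{Hest} implies that $H=0$ on
$(0,T]$. \ef

\noindent{\bf Proof of Theorem \ref{thm:3D}(b).}\ Here $\la^2$ is not integrable.
We compensate for this by a rate of convergence at $t=0$, a device known for the
Navier-Stokes equations, see for instance \cite{Bar}. Let $\kappa=\sigma/14$.

\vskip2mm
\noindent{\bf Step 1.} The rate. Let $v$ be either solution and $t\le1$. By
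\eqref{energy},
\[
\|v(t)-v_0\|^2+2\int_0^t\|\na v\|^2=2\int_\Omega(v_0-v(t))\cdot v_0 .
\]
Extend $v_0$ evenly in $z$, and let $\varphi$ be its mollification at scale $h\le1$
by a radial kernel. Then
\[
\dv\overline\varphi=0,\qquad\|v_0-\varphi\|\le Ch^\sigma,\qquad
\|\varphi\|_{W^{1,\infty}}\le Ch^{-5/2}.
\]
We use $\varphi$ in Definition \ref{def:weak}, with the convection term in
divergence form:
\[
\Big|\int_\Omega(v(t)-v_0)\cdot\varphi\Big|
\le Ch^{-5/2}\int_0^t\big(\|u\|\|v\|+\|v\|_{H^1}\big)\le Ct^{1/2}h^{-5/2}.
\]
Choosing $h=t^{1/7}$, we conclude that
\begin{equation}\label{rate}
\|\phi(t)\|^2+\int_0^t\|\na\phi\|^2\le Ct^{2\kappa}.
\end{equation}

\noindent{\bf Step 2.} The singular Gronwall argument. We fix $\delta_\sigma$ so
small that
\[
2C_1^2\delta_\sigma^2\le\ep_0,\qquad 2C_0\eta^2<\kappa,\qquad\mbox{where }
\eta:=4C_1\delta_\sigma .
\]
By Proposition \ref{prop:env}(c), \eqref{env} holds with $\la=\eta t^{-1/2}$ and
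some $T\le\eta^2$. From \eqref{rate} and \eqref{rough},
\[
\int_0^tg\le Ct^{2\kappa},\qquad Y(t)\le Ct^{\kappa-1/4}.
\]
Let $\theta=\frac14-C_0\eta^2>0$. Then $t^\theta Y(t)\to0$ as $t\to0$, and
\eqref{Yest} gives $(t^\theta Y)'\le t^\theta g$. Hence $Y(t)\le\int_0^tg$, and so
$H(t)\le Ct^{2\kappa}$. On the other hand, \eqref{Hest} yields for $0<s<t\le T$
\[
H(t)\le(t/s)^{4C_0\eta^2}H(s)\le Cs^{2\kappa-4C_0\eta^2}.
\]
Letting $s\to0$, we find $H=0$. \ef

\begin{Corollary}\label{cor:cont}
Let $v$ be the solution given by Theorem \ref{thm:2D} or Theorem \ref{thm:3D}. Let
$v^n$ be weak solutions, independent of $x_2$ in the first case, whose data tend to
$v_0$ in $L^2$. Then $v^n\to v$ in $C([0,T];L^2)\cap L^2(0,T;H^1)$ for all $T>0$.
\end{Corollary}

\pf By \eqref{energy}, $v^n$ is bounded in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$,
and $\p_tv^n$ is bounded in $L^2(0,T;(H^3\cap\cH)')$. By the Aubin-Lions and Ascoli
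theorems, every subsequence has a further subsequence which converges in
$L^2((0,T)\times\Omega)$ and in $C_w([0,T];L^2)$ for all $T$. Along it $w^n$
converges weakly in $L^2$. The limit is a weak solution with datum $v_0$, so it is
$v$.

Now let $t_n\to t$. Then $(v^n(t_n),\sqrt2\,1_{(0,t_n)}\na v^n)$ converges weakly
to $(v(t),\sqrt2\,1_{(0,t)}\na v)$. The $L^2$ norms converge by \eqref{energy}.
Thus the convergence is strong, which proves the claim. \ef

\end{document}
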